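\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ga}{\mathbb{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\kb}{{\bar k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\HdR}{H^1_{\mathrm{dR}}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\irr}{irr}
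\DeclareMathOperator{\rk}{rk}

\title{Differential Galois Groups of Affine Curves over Arbitrary Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an exact criterion for solving differential embedding problems with prescribed singularities on a given torsor, over any field of constants of characteristic zero. It extends Ramis's differential Abhyankar theorem from $\C$ to all such fields. In particular, we determine the connected groups that occur over each smooth affine curve over $\Q$.
\end{abstract}

\maketitle

\section*{Introduction}

The inverse problem of differential Galois theory asks for the Galois groups of linear differential equations. Its sharp form fixes a curve and the points where the equations may be singular. Over $\C$, Ramis solved the sharp form by means of the Stokes phenomenon (\cite{Ram}, \cite[Chapter~11]{vdPS}). His answer parallels Abhyankar's conjecture in characteristic $p$, proven by Raynaud and Harbater (\cite{Ray}, \cite{Har}).

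Much less has been known when the constants $k$ are not algebraically closed. Every linear algebraic group occurs over $k(x)$ if $k=\mathbb{R}$ \cite{Dyc}, if $k$ is a Laurent series field \cite{BHH}, and more generally, by Bachmayr, Harbater, Hartmann and Pop \cite{BHHP}, if $k$ is large and of infinite transcendence degree over $\Q$. These results do not prescribe the singular points, and they do not apply to number fields. Here we treat the sharp form over every field $k$ of characteristic zero.

Let $X$ be a smooth projective geometrically connected $k$-curve of genus $g$, with function field $F$. Let $S$ be a non-empty finite set of closed points, and put
\[
U=X\smallsetminus S,\qquad n=\#S(\kb),\qquad r=2g+n-1 .
\]
We call $G$ a \emph{differential Galois group over $U$} if it is the group of a Picard-Vessiot ring for the generic fiber of a vector bundle with connection on $U$. Write $L(G_\kb)$ for the subgroup generated by the tori of $G_\kb$. Our first result is the following (see Theorem~\ref{thm inverse}):

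\begin{introthm}\label{A}
A linear algebraic $k$-group $G$ is a differential Galois group over $U$ if and only if there is a geometrically connected $G$-torsor over $U$, and $G_\kb/L(G_\kb)$ is generated as an algebraic group by $r$ elements.
\end{introthm}

Thus a connected group occurs exactly when $\dim\Hom(G,\Ga)\le r$. For instance, every connected $\Q$-group without additive quotient is the Galois group of a system $y'=A(x)y$ with entries in $\Q[x]$ (Corollary~\ref{cor connected}).

Theorem~\ref{A} is a special case of a result on embedding problems. Picard-Vessiot rings without singularities on $U$ correspond to $G$-torsors $P$ over $U$ with a connection that is \emph{full}, in the sense that its Galois group is all of $G$. An embedding problem asks for a full lift of a full connection along an epimorphism of groups. Once the singularities are fixed, even split problems can be unsolvable (Example~\ref{ex Borel}). We find all the obstructions to solving a problem, split or not, on a given torsor (see Theorem~\ref{main}):

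\begin{introthm}\label{B}
Let $N$ be a closed normal subgroup of $G$, and let $P$ be a $G$-torsor over $U$. A full connection on $P/N$ lifts to a full connection on $P$ if and only if $P$ is geometrically connected and
\[
\dim H^1(G,V)\le \dim \HdR(U,V_P)
\]
for every simple $G/N^\circ$-module $V$.
\end{introthm}

Here $V_P$ is the associated bundle. Its connection is determined by the given one, and the right side is computed by an index formula. If $N^\circ$ has no additive quotient, the inequalities are automatic, and the lift can moreover be prescribed to any order at all points of $S$ but one. This is a differential analog of Pop's theorem on embedding problems with quasi-$p$ kernel \cite{Po95}.

We do not decide in general whether a geometrically connected torsor exists. That question involves no derivation, and for finite constant $G$ and $X=\mathbb{P}^1_\Q$ it contains the regular inverse Galois problem. We do settle it when $k$ is algebraically closed, so that embedding problems over $U$ are completely solved in that case (Corollary~\ref{cor closed}). Over large fields the torsors needed for split problems exist after shrinking $U$. Hence the two main theorems of \cite{BHHP} hold with no condition on the transcendence degree (Corollary~\ref{cor large}).

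The closest other results concern algebraically closed constants. Mitschi and Singer \cite{MS} realized connected groups over the projective line algebraically, with control of the singularities, and Hartmann \cite{Hrt} realized all groups over $k(x)$. All embedding problems over $k(x)$ were solved in \cite{BHHW} for $k=\C$, and in general by Feng and Wibmer \cite{FW} through a specialization theorem. Serafini and Wibmer \cite{SW} and Bell and Wibmer \cite{BW} used that theorem to transfer the \emph{regular singular} inverse and embedding problems on a punctured line from $\C$ to other algebraically closed fields.

The proof of Theorem~\ref{B} uses no patching, specialization or Stokes data. Following Kovacic \cite{Kov}, we separate reductive kernels from vector kernels. For vector kernels we compare two cohomology groups, as Serre did for covers of the affine line \cite{Ser}. For a reductive kernel we add to a fixed connection a term with values in a Cartan subalgebra and with a very high pole. The use of irregular singularities to force large Galois groups is familiar (\cite{Kat}, \cite{MS}, \cite{CMS}), as is the use of Fuchs's relation to bound degrees \cite{BB}. The new point is that the degree of a horizontal line can be bounded \emph{independently of the added pole}. That pole pushes every horizontal line very close to a weight space, and the degree bound then forces the line into the weight space.

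Section~\ref{lines} proves this statement about lines. Section~\ref{PV} relates Picard-Vessiot rings to torsors over $U$ and recalls some facts about slopes. Theorem~\ref{B} is proven in Section~\ref{embedding}, and Theorem~\ref{A} in Section~\ref{inverse}.

\section{Connections with high poles}\label{lines}

This section contains the degree bound that drives the construction in Section~\ref{embedding}. Here $k$ is algebraically closed. The valuation $v$ of a form $f\,dz$ over $k((z))$ is that of $f$. The valuation of a vector or matrix is the least valuation of an entry, and a vector of valuation zero is called \emph{primitive}. By the Levelt--Turrittin theorem, a differential module over a Laurent series field becomes triangular over a finite extension \cite[Chapter~3]{vdPS}.

\begin{lem}\label{lem local}
Let $A$ be an $m\times m$ matrix over $k((z))\,dz$. There are an integer $c\ge0$ and a finite set $\Sigma\subset k$ with the following property. If $w\in k[[z]]^m$ is primitive, $\eta\in k((z))\,dz$, and $v(dw+Aw-\eta w)\ge c$, then $\res\eta\in\Sigma$.
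\end{lem}

\begin{proof}
A substitution $z=u^e$ preserves the hypotheses and multiplies residues by $e$. So we may assume that $A'=J^{-1}AJ+J^{-1}dJ$ is upper triangular for some $J\in\mathrm{GL}_m(k((z)))$. Choose $b\ge1$ such that $J$, $J^{-1}$ and $A'$ have valuation at least $-b$, and put $c=(m+1)b$. The vector $w'=J^{-1}w$ satisfies
\[
-b\le v(w')\le b,\qquad v(dw'+A'w'-\eta w')\ge mb .
\]
Start with an index $i$ for which $v(w'_i)$ is minimal. As long as some $j>i$ has $v(w'_j)<v(w'_i)+b$, replace $i$ by $j$. After at most $m-1$ steps we have $-b\le v(w'_i)\le mb$, and $v(w'_j)\ge v(w'_i)+b$ for all $j>i$. Dividing the $i$-th entry of $dw'+A'w'-\eta w'$ by $w'_i$ shows that $A'_{ii}+dw'_i/w'_i-\eta$ has no pole. Hence $\res\eta=\res A'_{ii}+v(w'_i)$, which leaves finitely many possibilities.
\end{proof}

Now let $Y$ be a smooth connected projective curve with function field $E$, and let $Z\subset Y$ be finite and non-empty. Let $W=\bigoplus_\lambda W_\lambda$ be a finite dimensional $k$-vector space, with projections $\pi_\lambda$. Fix $A\in\End(W)\otimes\Omega_E$, and let $Z'$ be its set of poles outside $Z$.

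\begin{prop}\label{prop lines}
For every sufficiently large integer $\nu$ the following holds. Suppose that forms $a_\lambda\in\Omega_E$ satisfy:
\begin{enumerate}[(1)]
\item each $a_\lambda$ is regular outside $Z$ and vanishes to order at least $\nu$ on $Z'$;
\item each $a_\lambda$ has residue zero at every point of $Z$;
\item for $\lambda\ne\mu$, the form $a_\lambda-a_\mu$ has a pole of order at least $\nu$ at every point of $Z$.
\end{enumerate}
Then every line in $W\otimes E$ that is stable under $\nabla=d+A+\sum a_\lambda\pi_\lambda$ lies in some $W_\lambda\otimes E$.
\end{prop}

\begin{proof}
Use coordinates adapted to the decomposition. Let $b\ge0$ bound the pole orders of $A$. Choose $c$ and $\Sigma$ that work in Lemma~\ref{lem local} for $A$ at each point of $Z'$, and for each diagonal block $\pi_\lambda A\pi_\lambda$ at each point of $Z$. Assume $\nu>c+2b$.

Let $w$ span a stable line, with $\nabla w=\eta w$. For $y\in Y$ with local parameter $z$, put $m_y=v_y(w)$. Then $w_y=z^{-m_y}w$ is primitive, and $\nabla w_y=\eta_yw_y$ with $\eta_y=\eta-m_y\,dz/z$. Let $h$ be the degree of the pullback of $\mathcal{O}(1)$ under the map $Y\to\mathbb{P}(W)$ defined by $w$. By the residue theorem,
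\begin{equation}\label{Fuchs}
h=-\sum_y m_y=\sum_y\res_y\eta_y .
\end{equation}
Outside $Z\cup Z'$ the form $\eta_y$ is regular at $y$. For $y\in Z'$, condition (1) gives $\res_y\eta_y\in\Sigma$.

Let $y\in Z$. For every $\mu$ we have
\begin{equation}\label{components}
(\eta_y-a_\mu)\,\pi_\mu w_y=\pi_\mu(d+A)w_y,
\end{equation}
and the right side has valuation at least $-b$. Choose $\lambda$ such that $\pi_\lambda w_y$ is primitive. Then $v_y(\eta_y-a_\lambda)\ge-b$. By (3), $v_y(\eta_y-a_\mu)\le-\nu$ for $\mu\neq\lambda$, and therefore
\begin{equation}\label{close}
v_y(\pi_\mu w_y)\ge\nu-b\qquad(\mu\ne\lambda).
\end{equation}
Substituting this in \eqref{components} for the index $\lambda$ gives
\[
v_y\bigl((d+\pi_\lambda A\pi_\lambda)\pi_\lambda w_y-(\eta_y-a_\lambda)\pi_\lambda w_y\bigr)\ge\nu-2b>c .
\]
So $\res_y(\eta_y-a_\lambda)\in\Sigma$, and $\res_y\eta_y\in\Sigma$ by (2).

Since the characteristic is zero, \eqref{Fuchs} now gives $h\le h_0$, where $h_0$ depends only on $\Sigma$ and $\#(Z\cup Z')$. In particular, $h_0$ is independent of $\nu$ and of the $a_\lambda$. Assume also that $\nu>h_0+b$. Take one $y\in Z$, with $\lambda$ as above. For $\mu\ne\lambda$, divide a coordinate of $\pi_\mu w_y$ by a coordinate of $\pi_\lambda w_y$ that is a unit at $y$. The quotient has at most $h_0$ poles, counted with multiplicity. By \eqref{close} it vanishes at $y$ to order greater than $h_0$, so it is zero. Thus $w\in W_\lambda\otimes E$.
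\end{proof}

\section{Picard-Vessiot theory over affine curves}\label{PV}

We return to an arbitrary field $k$ of characteristic zero, with the notation of the Introduction. Fix a non-zero $k$-derivation of $F$ and a point $\infty\in S$, not necessarily rational. The curve $X'=X\smallsetminus\{\infty\}$ is affine. All groups are linear algebraic and all modules over them are finite dimensional, unless stated otherwise.

For a connection $M$ on $U$, the group $\HdR(U,M)$ is the cokernel of $\nabla$ on global sections. It classifies extensions of the trivial connection by $M$. Let $\irr(M)$ be the sum of the slopes of $M$, with multiplicity, over all points of $S(\kb)$. Deligne's index formula (\cite[II.6]{Del}, \cite[Section~2.9]{Kat}) states that
\begin{equation}\label{index}
\dim\HdR(U,M)=\dim H^0_{\mathrm{dR}}(U,M)+(r-1)\rk M+\irr(M).
\end{equation}
We use two more standard facts about slopes (\cite[II.1]{Del}, \cite[Chapter~2]{Kat}). They are multiplied by $e$ under a cover with ramification index $e$. If a matrix of forms $A$ has a pole of order $m\ge2$ with non-nilpotent leading coefficient, then the largest slope of $d+A$ is $m-1$.

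Let $P=\operatorname{Spec}R$ be a $G$-torsor over $U$. A \emph{connection} on $P$ is a $G$-equivariant derivation $R\to R\otimes_{\mathcal{O}(U)}\Omega(U)$ extending $d$. It induces a connection on the bundle $V_P$ associated with each $G$-module $V$. Since $U$ is affine, connections on $P$ exist, and they form an affine space under $H^0(U,(\Lie G)_P\otimes\Omega)$. For the same reason, if $N$ is normal in $G$, every connection on $P/N$ lifts to $P$. The lifts form an affine space under $H^0(U,(\Lie N)_P\otimes\Omega)$. In particular, the lift is unique if $N$ is finite.

Choose a point of $P(\kb)$. The functor $V\mapsto V_P$ then corresponds to a homomorphism from the Tannaka group of all connections on $U_\kb$ to $G_\kb$. Its image $\Gamma$ is the \emph{Galois group} of the connection. Over $\kb$, horizontal subbundles of $V_P$ correspond to $\Gamma$-stable subspaces of $V$, and horizontal maps correspond to $\Gamma$-equivariant ones. We call the connection \emph{full} if $\Gamma=G_\kb$. Applied to extensions, the functor gives a map
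\[
\kappa\colon H^1(G,V)\longrightarrow\HdR(U,V_P),
\]
which is $\End_G(V)$-linear and commutes with extension of $k$.

\begin{lem}\label{lem full}
Let $\nabla$ be a connection on $P=\operatorname{Spec}R$.
\begin{enumerate}[(a)]
\item $\nabla$ is full if and only if $R\otimes F$ is a Picard-Vessiot ring with group $G$. Every Picard-Vessiot ring for the generic fiber of a connection on $U$ arises in this way.
\item If $N$ is a finite normal subgroup, then $\nabla$ is full if and only if its image on $P/N$ is full and $P$ is geometrically connected.
\item If $\nabla$ is full, then $\kappa$ is injective for every $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Passage to the generic fiber is fully faithful on connections, and its image is closed under subquotients. The ring $R_\kb$ is associated with the regular representation $\kb[G]$. So the differential ideals and the constants of $R\otimes F\kb$ correspond to the $\Gamma$-stable ideals and the $\Gamma$-invariants of $\kb[G]$. Hence $R\otimes F\kb$ is simple with constants $\kb$ exactly when $\Gamma=G_\kb$. In that case $R\otimes F$ is a simple differential torsor with constants $k$, and so it is a Picard-Vessiot ring with group $G$ \cite[Prop.~1.12]{BHHW}. The converse holds because Picard-Vessiot rings remain so under extension of constants \cite[Prop.~2.3]{BHHP}.

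A Picard-Vessiot ring with group $G$ for a differential module $M$ gives a tensor functor from $G$-modules to subquotients of tensor constructions on $M$. If $M$ extends to a connection on $U$, this functor takes values in connections on $U$. It therefore comes from a torsor with connection over $U$.

(b) The scheme $P_\kb$ is connected if and only if the finite cover $(P/G^\circ)_\kb$ is, that is, if and only if $\Gamma$ meets every component of $G_\kb$. If $\Gamma$ surjects onto $(G/N)_\kb$, it contains $G_\kb^\circ$ for reasons of dimension.

(c) Over $\kb$, a horizontal splitting of an extension is a $\Gamma$-equivariant splitting.
\end{proof}

\begin{lem}\label{lem slopes}
Let $\Gamma$ be the Galois group of a connection, and let $W$ be a $\Gamma$-module with finite kernel. If the slopes of $W$ at a point of $S(\kb)$ are at most $\sigma\geq 0$, then so are those of every $\Gamma$-module.
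\end{lem}

\begin{proof}
Let $\mathcal{Q}=\bigcup_e z^{-1/e}\kb[z^{-1/e}]$. The grading of formal solutions by exponential factors defines a homomorphism to $\Gamma$ from the protorus with character group $\mathcal{Q}$ \cite[Section~3.2]{vdPS}. Let $I$ be the common kernel of the characters of degree at most $\sigma$ in $z^{-1}$. A module has all slopes at most $\sigma$ exactly when $I$ acts trivially on it. The character group of $I$ is torsion free, so $I$ is connected. Its image lies in the finite kernel of $W$ and is thus trivial.
\end{proof}

\begin{lem}\label{lem approx}
Let $M$ be a connection on $U$, and let $\cB$ be a vector bundle on $X'$ extending $M\otimes\Omega$. The image of $H^0(X',\cB)$ in $\HdR(U,M)$ has codimension at most $n\rk M$.
\end{lem}

\begin{proof}
Let $s\in S\smallsetminus\{\infty\}$, with completion $F_s$. The cokernel of $\nabla$ on $M\otimes F_s$ has dimension at most $\rk M$ over $k(s)$. Indeed, by the trace we may check this over a finite extension where $M$ is triangular, and in rank one it is immediate. So the classes that are exact over all these $F_s$ form a subspace of codimension at most $n\rk M$.

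Let $\omega$ represent such a class, with $\omega=\nabla m_s$ over $F_s$. As $X'$ is affine, some $m\in H^0(U,M)$ approximates all the $m_s$ as closely as we wish. Then $\omega-\nabla m$ is a section of $\cB$.
\end{proof}

\section{Differential embedding problems}\label{embedding}

A \emph{differential embedding problem over $U$} consists of an epimorphism $G\to H$ with kernel $N$, and an $H$-torsor $Q$ over $U$ with a full connection. A \emph{proper solution} is a $G$-torsor $P$ with a full connection, together with an isomorphism $P/N\cong Q$ of torsors with connection. By Lemma~\ref{lem full}(a), this is the notion of \cite{BHHW} and \cite{BHHP}, with the added requirement that all singularities lie in $S$. We treat reductive kernels first, and then vector kernels.

\begin{prop}\label{prop reductive}
Let $N$ be a connected reductive normal subgroup of $G$. Let $\nabla_0$ be a connection on a $G$-torsor $P$ whose image on $P/N$ is full. Let $\cA$ be a vector bundle on $X'$ extending $(\Lie N)_P\otimes\Omega$, and let $B>0$. Then there is a full connection $\nabla\in\nabla_0+H^0(X',\cA)$ such that $\irr(V_P)>B$ for every $G$-module $V$ on which $N$ acts non-trivially.
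\end{prop}

\begin{proof}
We may assume $N\ne1$. The twist of $N$ by $P$ under conjugation is a reductive group over $F$, and it has a maximal torus $\mathcal{T}$ defined over $F$ \cite[Theorem~18.2]{Bor}. Fix a maximal torus $T$ of $N_\kb$, and put $\fn=\Lie N_\kb$. Over an algebraic closure of $F$, the torsor is trivial and maximal tori are conjugate. So over some finite extension $E/F\kb$ there is a trivialization of $P$ that identifies $\mathcal{T}_E$ with $T_E$. Let $Y$ be the smooth projective $\kb$-curve with function field $E$, and let $Z$ be the set of its points above $\infty$.

In this trivialization $\nabla_0=d+A_0$ with $A_0\in\Lie G_\kb\otimes\Omega_E$. The sections of $\cA$ form a $k$-subspace of $\fn\otimes\Omega_E$ that spans it over $E$. We use the same letter for a character of $T$ and its differential.

\smallskip
\emph{Step 1. There is a $\beta\in H^0(X',\cA)$ such that every $E$-subspace of $\fn\otimes E$ stable under $\Lie T$ and under $\nabla_1=\nabla_0+\beta$ is an ideal.}

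Fix $t\in\Lie T$ with $\alpha(t)\ne0$ for all roots $\alpha$. The $\alpha$-component of $\nabla_1t=[A_0+\beta,t]$ is $[A_0,t]_\alpha-\alpha(t)\beta_\alpha$. The $\beta$ for which it vanishes lie in a proper affine subspace of $H^0(X',\cA)$. Since $k$ is infinite, we can choose $\beta$ so that none of these components vanishes.

Let $M$ be stable under $\Lie T$ and $\nabla_1$. Its normalizer in $\fn\otimes E$ is a $\nabla_1$-stable subalgebra containing $\Lie T$. It therefore contains the root components of $\nabla_1t$, divided by any non-zero form. So it contains every root space, and $M$ is an ideal.

From now on $\beta$ is fixed. Let $Z'$ be the set of poles of $A_1=A_0+\beta$ outside $Z$.

\smallskip
\emph{Step 2. For every $\nu>0$ there is an $a\in H^0(X',\cA)$ with values in $\Lie\mathcal{T}$ such that the following holds for every non-trivial character $\lambda$ of $T$. The form $\lambda(a)$ is regular outside $Z$ and vanishes to order at least $\nu$ on $Z'$. At each point of $Z$ it has residue zero and a pole of order at least $\nu$.}

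Let $t_1,\dots,t_l$ be an $F$-basis of $\Lie\mathcal{T}\otimes\Omega_F$. After multiplying by a suitable non-zero element of $\mathcal{O}(X')$, we may assume that the $t_j$ are sections of $\cA$, are regular on $Y\smallsetminus Z$, and vanish to order at least $\nu$ on $Z'$. The forms $\lambda(t_j)$ all lie in one finite dimensional $\kb$-vector space. So there is a constant $C$ with $|v_y(\lambda(t_j))|\le C$ whenever $y\in Z$ and $\lambda(t_j)\ne0$.

Consider the $f\in\mathcal{O}(X')$ with $\res_y(f\lambda(t_j))=0$ for all $y\in Z$, all $j$ and all $\lambda$. It suffices to let $\lambda$ run through a basis of the character group, and these finitely many residues take values in a fixed finite extension of $k$. Such $f$ therefore form a $k$-subspace of finite codimension, which contains functions with arbitrarily high poles at $\infty$. Choose $f_1,\dots,f_l$ in it, with pole orders satisfying $p_1\ge\nu+C$ and $p_{j+1}>p_j+2C$, and put $a=\sum f_jt_j$.

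If $\lambda$ is non-trivial, then some $\lambda(t_j)$ is non-zero. At each $y\in Z$, the non-zero terms $f_j\lambda(t_j)$ have distinct pole orders, all at least $\nu$. Thus $a$ has the required properties.

\smallskip
\emph{Step 3. For large $\nu$, the connection $\nabla=\nabla_1+a$ satisfies the proposition.}

Let $\sigma$ bound the slopes above $\infty$ of a faithful $G/N$-module. This number does not depend on $a$. Take $\nu$ greater than the pole orders of $A_1$, with
\[
(\nu-1)/[E:F\kb]>\max(B,\sigma).
\]
Also take $\nu$ large enough for Proposition~\ref{prop lines} to apply to $A_1$ acting on each exterior power of $\fn$, decomposed into weight spaces for $T$.

Suppose that $N_\kb$ acts non-trivially on a $G_\kb$-module $V$. Then so does $T$, because its conjugates generate $N_\kb$. At a point of $Z$, the matrix of $A_1+a$ on $V$ has a pole of order at least $\nu$, and its leading coefficient is a non-zero diagonal matrix. Hence
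\begin{equation}\label{big slope}
V_P\text{ has a slope greater than }\max(B,\sigma)\text{ above }\infty .
\end{equation}
In particular $\irr(V_P)>B$.

Let $\Gamma$ be the Galois group of $\nabla$, so that $\Gamma N_\kb=G_\kb$. Put $K=(\Gamma\cap N_\kb)^\circ$. The $\Gamma$-stable subspace $\Lie K$ of $\fn$ defines a horizontal subbundle of $\fn_P$, and so a $\nabla$-stable subspace $M\subseteq\fn\otimes E$. By Step~2 and Proposition~\ref{prop lines}, the line $\bigwedge^{\dim M}M$ lies in a weight space. Thus $M$ is stable under $T$, and hence under $\nabla_1=\nabla-a$. By Step~1 it is an ideal. The fiber $\Lie K$ of the subbundle is then an ideal of $\fn$.

It follows that $K$ is normalized by both $N_\kb$ and $\Gamma$, so it is normal in $G_\kb$. The connection on $P_\kb/K$ has Galois group $\Gamma/K$, which maps to $(G/N)_\kb$ with finite kernel. By Lemma~\ref{lem slopes}, all $G_\kb/K$-modules have slopes at most $\sigma$ above $\infty$. By \eqref{big slope}, $N_\kb$ acts trivially on all of them. Therefore $K=N_\kb$ and $\Gamma=G_\kb$.
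\end{proof}

\begin{ex}
Let $U=\mathbb{A}^1_\Q$, let $G=N$ be the anisotropic group $\mathrm{SO}_3$, and let $P$ be trivial. For $f\in\Q[x]$ consider
\[
y'=\begin{pmatrix}0&1&0\\-1&0&f\\0&-f&0\end{pmatrix}y .
\]
The part involving $f$ lies in a Cartan subalgebra and has no residue at infinity. Both root components of the remaining part are non-zero. The proof above shows that the Galois group is $\mathrm{SO}_3$ for every $f$ of sufficiently large degree.
\end{ex}

\begin{prop}\label{prop vector}
Let $V$ be a normal vector subgroup of $G$ that is simple as a $G$-module. Let $\nabla$ be a connection on a $G$-torsor $P$ whose image on $P/V$ is full. Write $\rho\colon H^1(G,V)\to\End_G(V)$ for the restriction of cocycles to $V$.
\begin{enumerate}[(a)]
\item If $\rho=0$, then $\nabla$ is full.
\item Let $I\subseteq H^0(U,V_P\otimes\Omega)$ be a $k$-subspace whose image in $\HdR(U,V_P)$ has dimension at least $\dim H^1(G,V)$. Then $\nabla+\omega$ is full for some $\omega\in I$.
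\end{enumerate}
\end{prop}

\begin{proof}
We first show that a lift of the connection on $P/V$ is full if its map $\kappa$ is injective for the module $V$. For this we may extend scalars to $\kb$, where $V$ is semisimple. Suppose that $\Gamma\ne G$. Since $\Gamma V=G$, the subspace $\Gamma\cap V$ is a proper $G$-submodule of $V$. A complementary submodule $V'\ne0$ gives $G=V'\rtimes\Gamma$. The map $v\gamma\mapsto v$ is a cocycle that vanishes on $\Gamma$, so $\kappa$ kills its class. It is not a coboundary, because coboundaries vanish on $V$. This proves the claim.

The ring $D=\End_G(V)$ is a division algebra, and the sequence of $D$-modules
\[
0\longrightarrow H^1(G/V,V)\longrightarrow H^1(G,V)\xrightarrow{\ \rho\ }D
\]
is exact. On $H^1(G/V,V)$ the map $\kappa$ is independent of the lift, and it is injective by Lemma~\ref{lem full}(c). This proves (a).

For (b) we may assume $\rho\ne0$. There is then a cocycle $c$ whose restriction to $V$ is the identity, and $H^1(G,V)=H^1(G/V,V)\oplus D[c]$. In the extension $V\oplus k$ defined by $c$, an element $u\in\Lie V=V$ sends $(0,1)$ to $(u,0)$. So replacing $\nabla$ by $\nabla+\omega$ adds the class of $\omega$ to $\kappa[c]$.

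As $\omega$ runs through $I$, the class $\kappa[c]$ runs through an affine space of dimension greater than $\dim H^1(G/V,V)$. We can thus choose it outside the $D$-subspace $\kappa(H^1(G/V,V))$. Then $\kappa$ is injective.
\end{proof}

Combining the two propositions gives Theorem~\ref{B}, with additional local control.

\begin{thm}\label{main}
Let $N$ be a closed normal subgroup of $G$, let $P$ be a $G$-torsor over $U$, and fix a full connection on $P/N$. Give $P/N^\circ$ the unique lift, and let $\nabla_0$ be any lift to $P$.
\begin{enumerate}[(a)]
\item A full lift to $P$ exists if and only if $P$ is geometrically connected and every simple $G/N^\circ$-module $V$ satisfies
\begin{equation}\label{criterion}
\dim H^1(G,V)\le\dim V^G+(r-1)\dim V+\irr(V_P).
\end{equation}
For geometrically connected $P$, the right side equals $\dim\HdR(U,V_P)$.
\item If a full lift exists, there is one that is regular singular at every point of $S\smallsetminus\{\infty\}$ at which $\nabla_0$ is regular singular.
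\item Suppose that $P$ is geometrically connected and $\Hom(N^\circ,\Ga)=0$. Then for every vector bundle $\cA$ on $X'$ extending $(\Lie N)_P\otimes\Omega$, there is a full lift in $\nabla_0+H^0(X',\cA)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem full}(b), geometric connectedness is necessary, and it implies that the connection on $P/N^\circ$ is full. In that case \eqref{index} gives the last sentence of (a), and Lemma~\ref{lem full}(c) shows that \eqref{criterion} is necessary. For the rest of the proof we may replace $N$ by $N^\circ$.

Let $N_0$ be the unipotent radical of $N$. Refine its lower central series to a chain
\[
N_0\supset N_1\supset\dots\supset N_m=1
\]
of normal $k$-subgroups of $G$ in which each $V_i=N_{i-1}/N_i$ is a vector group and a simple $G$-module. The group $N_0$ acts trivially on each $V_i$. Fix an extension $\cA$ as in (c). Let $\cA_i$ be its image in the generic fiber of $(\Lie (N/N_i))_P\otimes\Omega$, which is again a vector bundle on $X'$. Choose $B>0$ with
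\[
B\ge\dim H^1(G,V_i)+(n+1)\dim V_i\qquad\text{for all }i .
\]
Proposition~\ref{prop reductive}, applied to $N/N_0$ and $B$, gives a full connection on $P/N_0$ that differs from the image of $\nabla_0$ by a section of $\cA_0$. This fixes the connection on every $(V_i)_P$. If $N$ acts non-trivially on $V_i$, then \eqref{index} and $r\ge0$ give
\begin{equation}\label{room}
\dim\HdR(U,(V_i)_P)>\dim H^1(G,V_i)+n\dim V_i .
\end{equation}

(a) We lift successively to $P/N_1,\dots,P/N_m$. Inflation embeds $H^1(G/N_i,V_i)$ in $H^1(G,V_i)$. The dimension of the latter is at most $\dim\HdR(U,(V_i)_P)$, by \eqref{criterion} if $N$ acts trivially on $V_i$ and by \eqref{room} otherwise. So Proposition~\ref{prop vector}(b), with $I$ the space of all forms, gives a full lift at each stage.

(b) Take a faithful $G/N_0$-module $W$. At each point in question, choose a lattice in $W_P$ on which $\nabla_0$ has at most a simple pole. Choose $\cA$ so small that its sections act on these lattices without poles. For the lift constructed in (a), the bundle $W_P$ is then regular singular at these points, and hence so are the bundles of all $G/N_0$-modules. Every $G$-module is an iterated extension of such modules, and extensions preserve regular singularity.

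(c) Suppose we have a full connection on $P/N_{i-1}$ that differs from the image of $\nabla_0$ by a section of $\cA_{i-1}$. This section lifts to $\cA_i$, since $X'$ is affine. We obtain a connection on $P/N_i$.

If $N$ acts trivially on $V_i$, a cocycle with values in $V_i$ restricts to a homomorphism on $N$, which is zero by hypothesis. The connection on $P/N_i$ is then full by Proposition~\ref{prop vector}(a). Otherwise, let $I$ be the space of sections of $\ker(\cA_i\to\cA_{i-1})$. By Lemma~\ref{lem approx} and \eqref{room}, Proposition~\ref{prop vector}(b) applies to $I$. In both cases we get a full connection on $P/N_i$ that differs from the image of $\nabla_0$ by a section of $\cA_i$. Induction on $i$ completes the proof.
\end{proof}

\begin{ex}\label{ex Borel}
Let $U=\mathbb{A}^1_k$, so that $r=0$. Let $G=\Ga^m\rtimes\Gm$, with $\Gm$ acting by scalars. Realize the quotient $\Gm$ by $e^{f}$, where $f\in k[x]$ has degree $\delta\ge1$. The only simple module $V$ that can have $H^1(G,V)\ne0$ is the standard character. For it, $\dim H^1(G,V)=m$ and $\irr(V_P)=\delta$. So this split problem has a proper solution over $\mathbb{A}^1_k$ exactly when $m\le\delta-1$.
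\end{ex}

\begin{rem}\label{rem many points}
Restriction to $G^\circ$ is injective on $H^1(G,V)$, and a cocycle on $G^\circ$ is determined by its differential at the identity. Thus $\dim H^1(G,V)\le\dim G\cdot\dim V$, and \eqref{criterion} always holds when $r>\dim G$.
\end{rem}

The next two corollaries supply the torsor $P$. We write $\pi_0(G)=G/G^\circ$. Recall that the \'etale fundamental group of $U_\kb$ is free profinite of rank $r$.

\begin{cor}\label{cor closed}
Let $k$ be algebraically closed, and let $(G\to H,Q)$ be a differential embedding problem over $U$. Then $Q$ lifts to a $G$-torsor $P$, and the numbers $\irr(V_P)$ in \eqref{criterion} do not depend on the lift. A proper solution exists if and only if $\pi_0(G)$ is generated by $r$ elements and \eqref{criterion} holds for all simple $G/N^\circ$-modules.
\end{cor}

\begin{proof}
We show by induction on $\dim N$ that torsors over $U$ lift along every epimorphism. We use that $U$ has \'etale cohomological dimension at most one.

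Suppose $N$ is finite. The band of the gerbe of lifts is represented by a finite \'etale group scheme, because $\pi_1(U)$ is free. Classes of gerbes with this band are permuted simply transitively by $H^2$ of its center \cite[IV.3.3.3]{Gir}. That group vanishes, so the gerbe is neutral.

We may now assume that $N$ is connected and non-trivial. If $N$ is semisimple, replace $G$ by the normalizer of a Borel subgroup of $N$, which surjects onto $H$ with a smaller kernel. Otherwise $N$ contains a non-trivial vector group or torus $C$ that is normal in $G$. Lift to $G/C$ by induction. The remaining obstruction lies in $H^2(U,C')$ for a twist $C'$ of $C$. For a vector group this is zero, since $U$ is affine. A torus $C'$ splits over a finite \'etale cover, of degree $e$ say, whose Brauer group is zero by Tsen's theorem. So $e$ kills $H^2(U,C')$, which is thus a quotient of $H^2(U,C'[e])=0$.

Any two lifts of $Q$ to $G/N^\circ$ become isomorphic, with their connections, over a finite \'etale cover of $U$. Hence they give the same irregularities.

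The stated conditions are necessary by Theorem~\ref{main}(a). Conversely, suppose they hold. By Gasch\"utz's lemma, $r$ generators of $\pi_0(H)$ lift to $r$ generators of $\pi_0(G)$ \cite[Lemma~17.7.2]{FJ}. So $Q/H^\circ$ lifts to a connected $\pi_0(G)$-cover. Together with $Q$, this cover defines a torsor under the quotient $H\times_{\pi_0(H)}\pi_0(G)$ of $G$. Any lift of that torsor to $G$ is connected, and Theorem~\ref{main}(a) applies.
\end{proof}

By enlarging $S$ and using Remark~\ref{rem many points}, one recovers the solvability of all differential embedding problems over $k(x)$, proven in \cite{FW}.

\begin{cor}\label{cor large}
Let $k$ be any large field of characteristic zero. Then every split differential embedding problem over $F$ has a proper solution. In particular, every linear algebraic $k$-group is a differential Galois group over $F$.
\end{cor}

\begin{proof}
Let $G=N\rtimes H$, and let $Q$ be the given differential $H$-torsor over $F$. The twist $N_Q$ acts on the induced $G$-torsor $P_0$. It has a finite $F$-subgroup $\Delta$ that meets every geometric component \cite[Theorem~1.1]{Bri}. Choose a finite Galois extension $F_1/F$ that splits $\Delta$ and $Q/H^\circ$.

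By Pop's theorem, every finite split embedding problem over the function field of a curve over a large field has a proper regular solution (\cite{Po96}; see \cite[Section~4]{HS}). Apply this to $\Delta(F_1)\rtimes\Gal(F_1/F)\to\Gal(F_1/F)$. We get a $\Delta$-torsor over $F$ that remains connected over $F_1\kb$. Twisting $P_0$ by it gives a $G$-torsor $P$ with $P/N=Q$.

The absolute Galois group of $F\kb$ is transitive on the geometric points of $Q/H^\circ$. That of $F_1\kb$ is transitive on each fiber of $P/G^\circ\to Q/H^\circ$. So $P$ is geometrically connected over $k$. Extend these data to an affine curve $U$ with $r>\dim G$, and apply Theorem~\ref{main}(a) and Remark~\ref{rem many points}.
\end{proof}

\section{The inverse differential Galois problem}\label{inverse}

The inverse problem is the case $N=G$ of Theorem~\ref{main}. It remains to translate the inequalities into Ramis's condition on generators.

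\begin{lem}\label{lem generators}
Suppose that $\pi_0(G_\kb)$ is generated by $r$ elements. Then $G_\kb/L(G_\kb)$ is generated as an algebraic group by $r$ elements if and only if every simple $\pi_0(G)$-module $V$ satisfies
\begin{equation}\label{Ramis}
\dim H^1(G,V)\le\dim V^G+(r-1)\dim V .
\end{equation}
\end{lem}

\begin{proof}
Over $\kb$, a simple module becomes a sum of Galois conjugate simple modules, and every simple $\pi_0(G_\kb)$-module occurs in such a sum. Both sides of \eqref{Ramis} are additive and Galois invariant. So we may assume $k=\kb$. A cocycle with values in $V$ is a homomorphism on $G^\circ$, and so it vanishes on $L(G)$. We may therefore replace $G$ by $G/L(G)$, whose identity component is unipotent.

Let $\Phi$ be the abstract free group of rank $r$. For any surjection $\Phi\to\pi_0(G)$, the right side of \eqref{Ramis} is $\dim H^1(\Phi,V)$. If $\Phi\to G(k)$ has dense image, then $H^1(G,V)\to H^1(\Phi,V)$ is injective, and \eqref{Ramis} follows.

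Conversely, assume \eqref{Ramis}. Filter $G^\circ$ by normal subgroups of $G$ with simple vector quotients $V$, and lift a surjection $\Phi\to\pi_0(G)$ one step at a time. A lift exists at each step because $\Phi$ is free. Multiplying it by a cocycle $u\colon\Phi\to V$ adds $u$ to the pullback of any cocycle $c$ with $c|_V=\mathrm{id}$. Hence the proof of Proposition~\ref{prop vector} applies, with $\Gamma$ the closure of the image and $H^1(\Phi,V)$ in place of $\HdR$. It gives a lift with dense image at each step.
\end{proof}

We can now prove Theorem~\ref{A}.

\begin{thm}\label{thm inverse}
A linear algebraic $k$-group $G$ is a differential Galois group over $U$ if and only if
\begin{enumerate}[(i)]
\item there is a geometrically connected $G$-torsor over $U$, and
\item $G_\kb/L(G_\kb)$ is generated as an algebraic group by $r$ elements.
\end{enumerate}
In that case, every geometrically connected $G$-torsor over $U$ carries a full connection.
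\end{thm}

\begin{proof}
Condition (i) is necessary by Lemma~\ref{lem full}. Let $P$ be a geometrically connected $G$-torsor. Then $\pi_0(G_\kb)$ is a quotient of $\pi_1(U_\kb)$, so it is generated by $r$ elements. For a $\pi_0(G)$-module $V$, the connection $V_P$ becomes trivial on a finite cover, and so $\irr(V_P)=0$. By Theorem~\ref{main}(a) with $N=G$, the torsor $P$ carries a full connection if and only if \eqref{Ramis} holds for all simple $V$. By Lemma~\ref{lem generators}, this is equivalent to (ii).
\end{proof}

\begin{cor}\label{cor connected}
A connected linear algebraic $k$-group $G$ is a differential Galois group over $U$ if and only if $\dim\Hom(G,\Ga)\le r$. It is then realized by a system $dy=Ay$ with $A\in\Lie G\otimes\Omega(U)$. The differential Galois groups over $\mathbb{A}^1_k$ are exactly the connected groups with $\Hom(G,\Ga)=0$.
\end{cor}

\begin{proof}
The trivial torsor is geometrically connected. The only simple $\pi_0(G)$-module is $k$, and $H^1(G,k)=\Hom(G,\Ga)$, so \eqref{Ramis} is the stated inequality. For the affine line $r=0$, and then (ii) forces $G$ to be connected.
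\end{proof}

\begin{cor}
Let $k$ be algebraically closed. Then $G$ is a differential Galois group over $U$ if and only if $G/L(G)$ is generated as an algebraic group by $2g+n-1$ elements. The connection can be chosen regular singular away from any one given point of $S$.
\end{cor}

\begin{proof}
The condition is necessary by Theorem~\ref{thm inverse}. Suppose it holds, and let $\Delta\subseteq G$ be a finite subgroup meeting every component \cite{Bri}. There is a surjection $\pi_1(U)\to\pi_0(G)$, and it lifts to $\Delta$ because $\pi_1(U)$ is free. The induced $G$-torsor is connected. It carries a connection $\nabla_0$ with finite Galois group, which is regular singular everywhere. Theorems~\ref{thm inverse} and~\ref{main}(b) now give the assertion.
\end{proof}

\begin{thebibliography}{BHHW18}

\bibitem[BHH16]{BHH}
A.~Bachmayr, D.~Harbater, and J.~Hartmann.
Differential Galois groups over Laurent series fields.
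Proc. Lond. Math. Soc. \textbf{112} (2016), 455--476.

\bibitem[BHHP21]{BHHP}
A.~Bachmayr, D.~Harbater, J.~Hartmann, and F.~Pop.
Large fields in differential Galois theory.
J. Inst. Math. Jussieu \textbf{20} (2021); arXiv:1710.03183.

\bibitem[BHHW18]{BHHW}
A.~Bachmayr, D.~Harbater, J.~Hartmann, and M.~Wibmer.
Differential embedding problems over complex function fields.
Doc. Math. \textbf{23} (2018), 241--291.

\bibitem[BW26]{BW}
J.~Bell and M.~Wibmer.
A Gasch\"utz Lemma for linear algebraic groups with applications to the Riemann-Hilbert correspondence.
arXiv:2610.38919.

\bibitem[BB85]{BB}
D.~Bertrand and F.~Beukers.
\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es.
Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 181--192.

\bibitem[Bor91]{Bor}
A.~Borel.
\emph{Linear algebraic groups}, second edition. Springer, 1991.

\bibitem[Bri15]{Bri}
M.~Brion.
On extensions of algebraic groups with finite quotient.
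Pacific J. Math. \textbf{279} (2015), 135--153.

\bibitem[CMS05]{CMS}
W.~Cook, C.~Mitschi, and M.~Singer.
On the constructive inverse problem in differential Galois theory.
Comm. Algebra \textbf{33} (2005); arXiv:math/0403378.

\bibitem[Del70]{Del}
P.~Deligne.
\emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}.
Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Dyc08]{Dyc}
T.~Dyckerhoff.
The inverse problem of differential Galois theory over the field $\mathbb{R}(z)$.
arXiv:0802.2897.

\bibitem[FW22]{FW}
R.~Feng and M.~Wibmer.
Differential Galois groups, specializations and Matzat's conjecture.
arXiv:2209.01581.

\bibitem[FJ08]{FJ}
M.~Fried and M.~Jarden.
\emph{Field arithmetic}, third edition. Springer, 2008.

\bibitem[Gir71]{Gir}
J.~Giraud.
\emph{Cohomologie non ab\'elienne}. Springer, 1971.

\bibitem[Har94]{Har}
D.~Harbater.
Abhyankar's conjecture on Galois groups over curves.
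Invent. Math. \textbf{117} (1994), 1--25.

\bibitem[HS05]{HS}
D.~Harbater and K.~Stevenson.
Local Galois theory in dimension two.
Adv. Math. \textbf{198} (2005), 623--653.

\bibitem[Hrt05]{Hrt}
J.~Hartmann.
On the inverse problem in differential Galois theory.
J. reine angew. Math. \textbf{586} (2005), 21--44.

\bibitem[Kat90]{Kat}
N.~Katz.
\emph{Exponential sums and differential equations}.
Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem[Kov69]{Kov}
J.~Kovacic.
The inverse problem in the Galois theory of differential fields.
Ann. of Math. \textbf{89} (1969), 583--608.

\bibitem[MS96]{MS}
C.~Mitschi and M.~Singer.
Connected linear groups as differential Galois groups.
J. Algebra \textbf{184} (1996), 333--361.

\bibitem[Pop95]{Po95}
F.~Pop.
\'Etale Galois covers of affine smooth curves.
Invent. Math. \textbf{120} (1995), 555--578.

\bibitem[Pop96]{Po96}
F.~Pop.
Embedding problems over large fields.
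Ann. of Math. \textbf{144} (1996), 1--34.

\bibitem[Ram96]{Ram}
J.-P.~Ramis.
About the inverse problem in differential Galois theory: the differential Abhyankar conjecture.
In: \emph{The Stokes phenomenon and Hilbert's 16th problem}, World Scientific, 1996.

\bibitem[Ray94]{Ray}
M.~Raynaud.
Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar.
Invent. Math. \textbf{116} (1994), 425--462.

\bibitem[SW25]{SW}
T.~Serafini and M.~Wibmer.
The regular singular inverse problem in differential Galois theory.
arXiv:2501.07993.

\bibitem[Ser90]{Ser}
J.-P.~Serre.
Construction de rev\^etements \'etales de la droite affine en caract\'eristique $p$.
C. R. Acad. Sci. Paris \textbf{311} (1990), 341--346.

\bibitem[vdPS03]{vdPS}
M.~van der Put and M.~Singer.
\emph{Galois theory of linear differential equations}. Springer, 2003.

\end{thebibliography}
\end{document}
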